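\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Divisors of small degree]{On divisors of small degree on orthogonal modular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a prime divisor on an orthogonal modular variety of dimension $n\geq4$ is a Heegner divisor as soon as its degree is less than an absolute constant times the volume of the variety. More precisely, the monodromy group of any other prime divisor has covolume at most $C$ times the degree of the divisor, and in particular is arithmetic. The constant $C$ depends on neither the group nor the dimension. It follows that a modular form of weight $w$ vanishes on at most $Cw$ irreducible hypersurfaces of the domain other than hyperplane sections.
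\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Main results}

A basic step in the birational geometry of orthogonal modular varieties is to compare the volume of a divisor with that of the ambient variety. Gritsenko-Hulek-Sankaran \cite{GHS2} and Ma \cite{Ma} proved that large classes of these varieties are of general type by showing that the branch divisor is small in this comparison. Its components are Heegner divisors, whose volumes are given by mass formulae. For other divisors there is no such formula. In this paper we show that they are never small.

Let $V$ be a real quadratic space of signature $(2,n)$, and let $\D$ be a component of
\[
\{\C v\in\mathbb{P}(V_{\C}) \mid (v,v)=0,\ (v,\bar v)>0\}.
\]
Let $\LL=\OO(-1)|_{\D}$ be the Hodge bundle and $\omega$ the Chern form of its invariant metric. Let $\Gamma<{\rm O}^+(V)$ be an arithmetic group, cocompact or not, and put $X=\Gamma\backslash\D$. For a subgroup $\Lambda<\Gamma$ and a prime divisor $D\subset X$ we write
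\[
\vol(\Lambda)=\int_{\Lambda\backslash\D}\omega^n\in(0,\infty],\qquad \deg D=\int_D\omega^{n-1}.
\]
Thus $\vol(\Gamma)$ is twice the Hirzebruch-Mumford volume of \cite{GHS1}.

Choose an irreducible component $\tilde D$ of the inverse image of $D$ in $\D$. Its stabilizer $\Lambda_D<\Gamma$ is the \textit{monodromy group} of $D$. When $\Gamma$ acts freely, this is the image of $\pi_1(D_{\rm reg})$. We call $D$ a \textit{Heegner divisor} if $\tilde D$ is totally geodesic, or equivalently if $\tilde D=\D\cap y^{\perp}$ for a negative vector $y\in V$. In that case $\vol(\Lambda_D)=\infty$.

\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. If $n\geq4$ and $D\subset X$ is a prime divisor which is not a Heegner divisor, then
\[
\vol(\Lambda_D)\leq C\cdot\deg D.
\]
\end{theorem}

Nothing is assumed about the singularities of $D$. The constant is effectively computable, though large, and is independent of $n$, $\Gamma$ and $D$. The theorem contains the following two statements.

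\begin{corollary}\label{gap}
When $n\geq4$, every prime divisor of degree $<\vol(\Gamma)/C$ is a Heegner divisor.
\end{corollary}

\begin{corollary}\label{arithmetic}
When $n\geq4$, the monodromy group of every non-Heegner prime divisor $D$ is arithmetic, of index at most $C\deg D/\vol(\Gamma)$ in $\Gamma$.
\end{corollary}

The linear dependence on the volume is optimal. Indeed, a general hyperplane section of a fixed smooth $X$ stays prime in every finite unramified covering, and its ratio $\deg/\vol$ does not change.

For example, the moduli space of quasi-polarized $K3$ surfaces of degree $2d$ has volume of order $d^{10}$ (\cite{GHS1}). So each of its prime divisors is either a Noether-Lefschetz divisor or has degree at least a constant times $d^{10}$. By contrast, the degree of the unigonal divisor is bounded independently of $d$. Griffiths and Schmid \cite{GS} asked whether geometric monodromy groups are arithmetic. This is false in general, but by Corollary \ref{arithmetic} it holds for every family of polarized $K3$ surfaces with $18$ moduli and generic Picard number one.

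Let us place these results among earlier ones. The divisor of a modular form of weight $w>0$ has degree $w\vol(\Gamma)$, and the singular weight bound says that $w\geq n/2-1$. This gives no information on the individual components. Frączyk and Lowe \cite{FL1}, \cite{FL2} proved linear lower bounds for the volume of minimal submanifolds of small codimension in compact quotients for split groups of large rank and for $F_4^{(-20)}$. We owe to their work the idea of bounding a volume from below by means of the decay of matrix coefficients. In their range of codimension there are no exceptional submanifolds, whereas here the bound fails for Heegner divisors, and the problem is to show that it fails for nothing else. Finite index theorems for $\pi_1$ such as Nori's \cite{No} assume positivity of the normal bundle, which we do not have.

Our method is limited to divisors and to $n\geq4$. We do not know whether analogous statements hold in higher codimension, for Siegel threefolds, or for congruence ball quotients.

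\subsection{Structure of the proof}\label{ssec:outline}

If $D$ is not Heegner, no nontrivial automorphism of $\D$ fixes $\tilde D$ pointwise. Passing to a finite-index subgroup of $\Gamma$, with the same $\tilde D$, therefore multiplies $\vol(\Lambda_D)$ and $\deg D$ by the same number. So we may assume that $\Gamma$ is neat and contained in the identity component $G=\SO^+(V)$. We write
\[
\Lambda=\Lambda_D,\qquad X_\Lambda=\Lambda\backslash\D,\qquad Z=\Lambda\backslash\tilde D\subset X_\Lambda,\qquad k=\frac{\deg D}{\vol(\Lambda)}.
\]
Here $k=0$ if $\vol(\Lambda)=\infty$. We have to bound $k$ from below.

A resolution $Y\to D$ lifts to a map $f\colon Y\to Z$. Embed the Baily-Borel compactification $X^*$ by a power of $\LL$. Its boundary has dimension $\leq1$ and $n\geq4$, so $n-2$ general hyperplanes cut out a smooth \textit{compact} curve $\Sigma\subset Y$. We define the \textit{normal slope} of $D$ by
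\[
s(D)=\frac{\deg f^*\OO(Z)|_\Sigma}{\deg\LL|_\Sigma}.
\]
Heegner divisors have normal slope $-1$. We estimate $s(D)$ from the two sides.

\begin{theorem}\label{lower}
If $D$ is not a Heegner divisor, then $s(D)\geq-1+1/400$.
\end{theorem}

\begin{theorem}\label{upper}
There is an absolute constant $C_0$ such that, for every prime divisor $D$ and every real number $S\geq C_0$,
\[
s(D)\leq-1+C_0/S+ke^{2S}.
\]
\end{theorem}

Taking $S=800C_0$, we obtain $k\geq e^{-1600C_0}/800$ for non-Heegner $D$. This is Theorem \ref{main}.

Theorem \ref{lower} is proved in \S\ref{sec:lower} by intersection theory. Inequalities for the normal bundle whose equality case characterizes special subvarieties are known as relative proportionality (Müller-Stach-Viehweg-Zuo \cite{MVZ}). What we add is a gap next to the equality case. In the gap rigidity of Eyssidieux-Mok \cite{EM} the hypothesis is pointwise, while ours is numerical. The proof uses the bundle of isotropic tangent directions, following Mok's approach to metric rigidity \cite{Mok}.

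Theorem \ref{upper} is analytic. For Heegner divisors, negativity of the self-intersection was studied by Barros-Flapan-Zuffetti \cite{BFZ} by means of Eisenstein series. For a general divisor we argue as follows. In \S\ref{sec:hodge} we write $[Z]=k\omega+\eta+dd^cu$ with $\eta$ harmonic, and express $s(D)$ by the norm of $\eta$. In \S\ref{sec:upper} we count pairs of points of $Z$ on a random geodesic disc. The diagonal pairs give a lower bound for this count. When $k$ is small, the terms $k\omega$ and $dd^cu$ contribute almost nothing, so $\eta$ must be large. This is analogous to the screening sum rules for Coulomb gases \cite{SL}.

We close the introduction with two applications.

\subsection{Zeros of modular forms}

Let $F$ be a nonzero modular form of weight $w$ for $\Gamma$, which we may take neat. If ${\rm div}(F)=\sum m_iD_i$ on $X$, then $\sum m_i\deg D_i=w\vol(\Gamma)$. The inverse image of $D_i$ in $\D$ has $\vol(\Lambda_{D_i})/\vol(\Gamma)$ components. Hence we obtain a bound which does not involve the level.

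\begin{corollary}
Let $n\geq4$. Apart from hyperplane sections, the divisor on $\D$ of a nonzero modular form of weight $w$ has at most $Cw$ irreducible components, counted with multiplicity.
\end{corollary}

\subsection{The effective cone}

Peterson \cite{Pe} asked whether the Noether-Lefschetz divisors generate the effective cone of the $K3$ moduli space (see also \cite{BM}). Our results confine the remaining divisors to a round cone of universal aperture around $\lambda=c_1(\LL)$.

\begin{corollary}
Let $n\geq4$ and $\Gamma$ be neat. Every effective $\R$-divisor $E$ on $X$ without Heegner component satisfies
\[
(E^2\cdot\lambda^{n-2})\,(\lambda^n)\geq-C\,(E\cdot\lambda^{n-1})^2.
\]
\end{corollary}

Here $E^2\cdot\lambda^{n-2}$ is computed on a compact complete intersection surface. To see this, write $E=\sum c_iD_i$. We have $D_i^2\cdot\lambda^{n-2}\geq s(D_i)\deg D_i\geq-\deg D_i$ by Theorem \ref{lower}, and $\deg D_i\leq C(\deg D_i)^2/\lambda^n$ by Corollary \ref{gap}. The mixed terms are nonnegative.

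\section{Convention}\label{sec:convention}

From now on $n\geq4$ and $\Gamma<G$ is neat. We put $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$. Norms and balls $B(z,r)\subset\D$ refer to $\omega$. Functions on $X_\Lambda$ are integrated against $\omega^n$, and $dg$ is the invariant measure on $\Lambda\backslash G$ that projects to $\omega^n$.

Choose an orthogonal basis $f_1,f_2,e_1,\dots,e_n$ of $V$ with $(f_i,f_i)=1$ and $(e_i,e_i)=-1$. It determines a point $o\in\D$ with stabilizer $K=\SO(2)\times\SO(n)$. Let $X_i$ and $Y_i$ be the infinitesimal boosts of the planes $\la f_1,e_i\ra$ and $\la f_2,e_i\ra$. They form a basis of $T_o\D$. We write $Z_i$ for the $(1,0)$-part of $X_i$, and put $h_\tau=\exp(\tau X_1)$. On the Weyl chamber $\{a_1X_1+a_2Y_2\mid a_1\geq a_2\geq0\}$ the sum of the positive roots is $2\rho=na_1+(n-2)a_2$.

Let $\bar X$ be a smooth projective toroidal compactification with simple normal crossing boundary, $\Omega$ its logarithmic cotangent bundle, and $T=\Omega^{\vee}$. We use the following properties of Mumford's canonical extensions \cite{Mu}. The extension of $\LL$ is the pullback of an ample $\mathbb{Q}$-line bundle on $X^*$, and $\Omega\simeq\LL\otimes(\LL^\perp/\LL)$. Hence there is a nondegenerate quadratic form
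\[
q\colon S^2T\to\LL^{-2},\qquad\text{and}\qquad T\otimes\LL^2\simeq\Omega.
\]
The rational Chern classes obey the same relation as on the quadric:
\begin{equation}\label{eqn:chern}
c(T)=(1-\lambda)^{n+2}/(1-2\lambda).
\end{equation}
Finally, $\Omega$ is the smallest step of the Hodge filtration of the variation $\wedge^2V$, whose local monodromies are unipotent. So $\Omega$ is nef by the Fujita-Kawamata semipositivity theorem (\cite{Ka}, \cite{FF}).

\section{Lower bound of the normal slope}\label{sec:lower}

In this section we prove Theorem \ref{lower}. We assume throughout that $D$ is not Heegner.

\subsection{The second fundamental form}

In a tube domain realization, $\LL$ is generated by $e(z)=l'+z-\frac12(z,z)l$, where $l,l'$ is a hyperbolic pair and $z\in\la l,l'\ra^\perp_{\C}$. We take linear coordinates in which $q=\sum dz_i^2$. Let $t$ be a reduced local equation of $\tilde D$, with gradient $\nabla t=(t_i)$ and Hessian $(t_{ij})$. Where $\sum t_i^2\neq0$, the form $q$ is nondegenerate on the tangent space of $\tilde D$. There we let ${\rm II}(t)$ be the trace-free part, with respect to $q$, of the restriction of the Hessian to this tangent space.

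This does not depend on the realization. Indeed, the vector $y=\nabla t-(\nabla t,z)l$ is a lift of $dt$ to $\LL^\perp$, and along a curve in $\tilde D$ we have
\[
(y,\ddot e)=-\sum t_{ij}\dot z_i\dot z_j,\qquad (e,\ddot e)=-q(\dot z).
\]
So the Hessian modulo $q$ is determined by $dt$ and the flat connection. As this connection is algebraic, ${\rm II}$ is a rational homomorphism from the conormal bundle of $D$ to $S^2\Omega^1_D$, provided it is defined somewhere.

\begin{lemma}\label{lem:nondeg}
Neither $\sum t_i^2$ nor ${\rm II}(t)$ vanishes identically on $\tilde D$.
\end{lemma}

\begin{proof}
We work near a general point of $\tilde D$. Suppose that $\sum t_i^2=\mu t$ for a holomorphic function $\mu$. The vector field $v=\sum t_i\partial_i$ is tangent to $\tilde D$, and $v(t_j)=\mu t_j/2$ on $\tilde D$. So the integral curves of $v$ in $\tilde D$ are straight lines.

Suppose next that $\sum t_i^2\neq0$ and ${\rm II}(t)=0$. The unit normal $\mathbf{n}=\nabla t/(\sum t_i^2)^{1/2}$ satisfies $d\mathbf{n}=\mu\,dz$ on $\tilde D$ for a function $\mu$. Then $d\mu\wedge dz_i=0$ for all $i$, so $\mu$ is constant and $\mathbf{n}=\mu z+c$. Hence $\tilde D$ is locally a hyperplane or a quadric.

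In both cases an open subset of $\tilde D$ is covered by pieces of lines. The hyperbolic Ax-Lindemann theorem \cite{KUY} says that the Zariski closure in $X$ of the image of an irreducible algebraic subvariety of $\D$ is weakly special. So an open subset of $D$ is covered by weakly special subvarieties of positive dimension contained in $D$. Each of them is the image of $\D_1\times\{\text{point}\}$, where $\D_1\times\D_2\subset\D$ uniformizes a special subvariety (\cite{Moo}). This special subvariety is not $X$, because $\D$ is irreducible. There are countably many special subvarieties, so $D$ is one of them by Baire's theorem. Then $\tilde D$ is totally geodesic, contrary to our assumption.
\end{proof}

Take a smooth projective birational model $\bar Y$ of $D$ mapping to $\bar X$, and let $Y$ be the inverse image of $X$. We omit pullbacks from the notation, and identify line bundles with their classes in intersection numbers. After blowing up, the conormal bundle of $D$ extends to a line subbundle $N^{-1}\subset\Omega$ on $\bar Y$. The quotient $Q$ is nef of rank $n-1$, and we have
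\begin{equation}\label{eqn:normal}
0\to Q^{\vee}\to T\to N\to0.
\end{equation}
After blowing up further, the image of ${\rm II}$ extends to a line subbundle $M^{-1}\subset S^2Q$.

For divisor classes on $\bar Y$ we write $\la A,B\ra=(A\cdot B\cdot\lambda^{n-3})/\lambda^{n-1}$. We put
\[
P=N+\lambda,\quad R=M+\lambda,\quad p=\la P,\lambda\ra,\quad r=\la R,\lambda\ra,\quad b=1+s(D).
\]
We want to show that $b\geq1/400$.

\begin{lemma}\label{lem:degree}
The class $2P$ is effective, and we have $0\leq p\leq b$ and $r\leq3b$.
\end{lemma}

\begin{proof}
The restriction of the dual form of $q$ to $N^{-1}$ is a section $\delta$ of $N^2\otimes\LL^2$, which is nonzero by Lemma \ref{lem:nondeg}. So $2P$ is effective and $p\geq0$.

On $Y$ we have nonzero holomorphic maps
\[
f^*\OO(-Z)\to N^{-1},\qquad f^*\OO(-Z)\to M^{-1}\otimes N^2\otimes\LL^2,
\]
given by $t\mapsto dt$ and $t\mapsto\delta\cdot{\rm II}(t)$. The second has no pole because the Hessian is holomorphic and $\delta$ is, up to a unit, the determinant of $q|_{Q^\vee}$. Taking degrees on a general curve $\Sigma$, we get $p\leq b$ and $r\leq b+2p$.
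\end{proof}

\subsection{Isotropic asymptotic directions}

\begin{lemma}\label{lem:key}
With $\kappa=3(n-2)/(4n-6)$, we have
\begin{equation}\label{eqn:key}
1-\kappa\leq(2-\kappa)p+(1-\kappa)r+\kappa\la P,R\ra.
\end{equation}
\end{lemma}

\begin{proof}
Let $\pi\colon\mathbb{P}\to\bar Y$ be the bundle of lines in $Q^\vee$. It has dimension $2n-3$, and $\xi=c_1(\OO(1))$ is nef. The form $q$ defines a divisor of class $2\xi-2\lambda$. This divisor is irreducible, since it contains no fiber and meets a general fiber in a smooth quadric of dimension $n-3\geq1$. The inclusion $M^{-1}\subset S^2Q$ defines a divisor of class $2\xi+M$. It does not contain the first one, because a nonzero trace-free form is not a multiple of $q$. Therefore
\begin{equation}\label{eqn:positive}
(\xi-\lambda)(2\xi+M)\,\xi^{2n-5}\geq0.
\end{equation}

By \eqref{eqn:chern} and \eqref{eqn:normal},
\[
\sum_{j\geq0}\pi_*\bigl((\xi-\lambda)\xi^{n-3+j}\bigr)=\frac{1-\lambda}{c(Q^\vee)}=(1+N)\,\frac{1-2\lambda}{(1-\lambda)^{n+1}}=(1+N)\sum_j\gamma_j\lambda^j,
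\]
where $\gamma_j=\binom{n+j}{j}\frac{n-j}{n+j}$. One computes that $\gamma_{n-1}=\gamma_{n-2}>0$ and $\gamma_{n-3}=\kappa\gamma_{n-2}$. So \eqref{eqn:positive} reads
\[
2+2\la N,\lambda\ra+\la M,\lambda\ra+\kappa\la M,N\ra\geq0.
\]
Substituting $N=P-\lambda$ and $M=R-\lambda$ gives \eqref{eqn:key}.
\end{proof}

\subsection{Proof of Theorem \ref{lower}}

It remains to bound $\la P,R\ra$. We use two nef classes. First, $N\otimes\LL^2$ is a quotient of $T\otimes\LL^2\simeq\Omega$, so $P+\lambda$ is nef. Since $2P$ is effective, this gives $\la P,P\ra\geq-p$.

Second, $Q^\vee\otimes N$ is a quotient of $\wedge^2T$ by \eqref{eqn:normal}, so $Q^\vee\otimes N\otimes\LL^4$ is nef. As $M$ is a quotient of $S^2Q^\vee$, the class
\[
H=M+2N+8\lambda=R+2P+5\lambda
\]
is nef. Its degree $h=\la H,\lambda\ra$ satisfies $0\leq h\leq5+5b$.

By the Hodge index theorem, $\la\ ,\ \ra$ is negative semidefinite on $\lambda^\perp$. Hence
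\[
(\la P,H\ra-ph)^2\leq(p^2-\la P,P\ra)(h^2-\la H,H\ra)\leq(p^2+p)h^2.
\]
We also have $\la P,R\ra=\la P,H\ra-2\la P,P\ra-5p\leq\la P,H\ra$. Since $0<\kappa<3/4$, Lemmas \ref{lem:degree} and \ref{lem:key} give
\[
\frac14<5b+\frac{15}{4}(1+b)\bigl(b+\sqrt{b+b^2}\bigr).
\]
The right-hand side increases with $b\geq0$ and is less than $0.22$ at $b=1/400$. This proves Theorem \ref{lower}.

\section{Hodge decomposition of the divisor}\label{sec:hodge}

Now let $D$ be any prime divisor. This section proves the following.

\begin{proposition}\label{prop:hodge}
There exist a real function $u\in L^2(X_\Lambda)$, of mean zero if $\vol(\Lambda)<\infty$, and a real primitive $L^2$-harmonic $(1,1)$-form $\eta$ on $X_\Lambda$, such that
\begin{equation}\label{eqn:hodge}
[Z]=k\omega+\eta+dd^cu,
\end{equation}
\begin{equation}\label{eqn:norm}
-\int_{X_\Lambda}\eta^2\wedge\omega^{n-2}=(k-s(D))\deg D.
\end{equation}
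\end{proposition}

For compact $X_\Lambda$ this is ordinary Hodge theory, so our concern is convergence. The implied constants in this section may depend on $X$ and $D$. They do not enter the final estimate.

\subsection{Two estimates at the cusps}

\begin{lemma}\label{lem:L2}
If $F\neq0$ is a modular form for $\Gamma$ with Petersson norm $\|F\|\leq1$, then $\varphi=\log\|F\|^2$ belongs to $L^2(X)$.
\end{lemma}

\begin{proof}
Let $w$ be the weight of $F$. We may assume that $F(o)\neq0$. Let $z\in K\exp(a_1X_1+a_2Y_2)o$ with $a_1\geq a_2\geq0$. In the Harish-Chandra realization centered at $o$,
\[
\|F(z)\|^2=|F(z)|^2(1-t_+^2)^w(1-t_-^2)^w,\qquad t_\pm=\tanh\frac{a_1\pm a_2}{2}.
\]
By subharmonicity of $\log|F|$, the mean of $|\varphi|=-\varphi$ on the circle $\{e^{\sqrt{-1}\vartheta}z\}$ is $O(1+a_1)$. This circle is an orbit of the center of $K$, of length $O(e^{a_1+a_2})$. So the infimum of $|\varphi|$ on $B(z,1)$ is $O((1+a_1)e^{a_1+a_2})$. Since $\varphi\leq0$ and $dd^c\varphi\geq-w\omega$, the compactness theorem for plurisubharmonic functions (\cite{Ho} \S4.1) gives
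\[
\|\varphi\|_{L^2(B(z,1))}=O\bigl(1+\inf_{B(z,1)}|\varphi|\bigr)=O((1+a_1)e^{a_1+a_2}).
\]

The integral over $X$ of the square of the left-hand side is a constant multiple of $\int_X\varphi^2$. Cover $X$ by finitely many Siegel sets (\cite{Bo1}). On each of them the integral is bounded by a multiple of the integral of
\[
(1+a_1)^2e^{2(a_1+a_2)}e^{-2\rho}=(1+a_1)^2e^{-(n-2)a_1-(n-4)a_2}
\]
over a subcone of the Weyl chamber. This converges because $n\geq4$.
\end{proof}

Let $F_0,F_1,\dots$ be modular forms of weight $w_0$ which embed $X^*$. We put $\sigma=w_0^{-1}\log\sum\|F_i\|^2$ and $\theta=\omega+dd^c\sigma$. Thus $w_0\theta$ is the Fubini-Study form.

\begin{lemma}\label{lem:bounded}
The forms $\theta$ and $d\sigma$ are bounded on $X$.
\end{lemma}

\begin{proof}
By Borel \cite{Bo2}, two sequences in $X$ whose mutual distance tends to $0$ cannot converge to different points of $X^*$. In other words, $X\to X^*$ is uniformly continuous. By Cauchy's estimate, a holomorphic function near a point of $X^*$ therefore has bounded differential on the part of a smaller neighborhood lying in $X$. This bounds $\theta$.

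For a real isotropic vector $l\neq0$, let $e_l$ be the section of $\LL$ over $\D$ with $(e_l,l)=1$. The stabilizer of $\R l$ is transitive on $\D$ and multiplies $e_l$ by constants, so $d\log\|e_l\|$ is bounded. By the construction of $X^*$ (\cite{BB}), near each boundary point there is an $l$ such that the functions $F_i/e_l^{w_0}$ extend holomorphically without common zero. Hence $d(\sigma-\log\|e_l\|^2)$ is bounded near that point. We conclude by compactness of $X^*$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:hodge}}

Define $\Box$ by $dd^cv\wedge\omega^{n-1}=(\Box v)\omega^n$. It is a positive multiple of the Laplace-Beltrami operator. Cutting off the Green function of $\D$, we obtain a compactly supported $K$-invariant function $\mathsf{g}\geq0$, positive on $B(o,2)$, such that $\Box\mathsf{g}=\mathsf{r}-\delta_o$ with $\mathsf{r}$ smooth. Necessarily $\int\mathsf{r}=1$. Let $\mu=[Z]\wedge\omega^{n-1}$, a measure of total mass $\deg D$.

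Choose a cusp form $F\neq0$ vanishing on $D$, with $\|F\|\leq1$, and let $w$ and $\varphi$ be as in Lemma \ref{lem:L2}. The sum of $\mathsf{g}*\mu$ over the fibers of $X_\Lambda\to X$ is at most
\[
\mathsf{g}*([{\rm div}F]\wedge\omega^{n-1})=w\textstyle\int\mathsf{g}+\mathsf{r}*\varphi-\varphi\ \in L^2(X).
\]
Hence $\mathsf{g}*\mu\in L^1\cap L^2(X_\Lambda)$. It follows that $\deg D<\infty$, and that the local mass $\mathfrak{m}(z)=\mu(B(z,1))$, computed in $\D$, is in $L^2(X_\Lambda)$. Then $\mathsf{r}*\mu$ is in $L^2$ too.

The function $\mathsf{r}*\mu-k$ is in $L^2$, and has mean zero when $\vol(\Lambda)<\infty$. By property (T), $\Box$ has a spectral gap, so $\mathsf{r}*\mu-k=\Box u_1$ for some $u_1\in L^2$. Put $u=u_1-\mathsf{g}*\mu$, and subtract the mean if the volume is finite. Then $\Box u=\mu-k$. So the current $\eta$ defined by \eqref{eqn:hodge} is closed and primitive, hence harmonic. Interior elliptic estimates on $\D$ give
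\[
|\eta(z)|=O\bigl(\mathfrak{m}(z)+k+\|u\|_{L^2(B(z,1))}\bigr),
\]
and the same for the covariant derivatives of $\eta$. So all of these are in $L^2$. The estimate $|\eta(z)|=O(\|\eta\|_{L^1(B(z,1))})$ shows moreover that
\begin{equation}\label{eqn:L1}
\textstyle\int|\eta|\,d\mu=O\bigl(\int|\eta|\,\mathfrak{m}\bigr)<\infty.
\end{equation}

We turn to \eqref{eqn:norm}. Smoothing the characteristic functions of large balls by a fixed kernel, we get cutoff functions $\chi_j$ on $X_\Lambda$ such that the forms $dd^c\chi_j$ are uniformly bounded and their supports leave every compact set. Pair \eqref{eqn:hodge} with $\chi_j\eta\wedge\omega^{n-2}$. Since $|u||\eta|$ is integrable, the limit is
\begin{equation}\label{eqn:pair}
\int_Z\eta\wedge\omega^{n-2}=\int_{X_\Lambda}\eta^2\wedge\omega^{n-2}.
\end{equation}

Let $\alpha$ be either $\omega$ or $k\omega+\eta$. By Lemma \ref{lem:bounded}, $\theta^{n-2}-\omega^{n-2}$ is the differential of a bounded form on $X$. We apply Stokes' theorem on $Y$, with cutoff functions pulled back from $X$ whose gradients tend to $0$ uniformly. By \eqref{eqn:L1} there is no boundary term, so
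\[
\int_Y\alpha\wedge\omega^{n-2}=\int_Y\alpha\wedge\theta^{n-2}=w_0^{2-n}\int_\Sigma\alpha.
\]
The last equality is Crofton's formula. Since $k\omega+\eta$ represents $c_1(\OO(Z))$, the ratio of the results for the two choices of $\alpha$ is $s(D)$. Together with \eqref{eqn:pair}, this proves \eqref{eqn:norm}.

\section{Upper bound of the normal slope}\label{sec:upper}

In this section we prove Theorem \ref{upper}. We view $u$ as a function on $\Lambda\backslash G$, and $\eta$ as the trace-free Hermitian matrix
\[
\eta_{ij}(g)=\eta(gZ_i,g\bar Z_j)/\omega(Z_1,\bar Z_1).
\]
For $x=\cosh\tau\geq1$ we put
\[
\Phi(x)=\int_{\Lambda\backslash G}\eta_{11}(gh_\tau)\eta_{11}(g)\,dg,\qquad
\Psi(x)=\frac14\int_{\Lambda\backslash G}u(gh_\tau)u(g)\,dg.
\]
We compute $\Phi$ in \S\ref{ssec:Phi}, bound $\Psi$ in \S\ref{ssec:Psi}, and relate both to $\deg D$ in \S\ref{ssec:count}.

\subsection{The harmonic part}\label{ssec:Phi}

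By Kuga's lemma (\cite{BW} Chapter II), a form is harmonic if and only if its components are annihilated by the Casimir operator. Closedness of $\eta$ means that
\begin{equation}\label{eqn:closed}
Z_l\eta_{ij}=Z_i\eta_{lj},\qquad\bar Z_l\eta_{ij}=\bar Z_j\eta_{il}.
\end{equation}

\begin{lemma}\label{lem:codazzi}
The matrix $(\eta_{ij})$ is real symmetric, and $X_l\eta_{ij}$ is symmetric in $l,i,j$.
\end{lemma}

\begin{proof}
Transposition commutes with $K$, so $A_{ij}=\eta_{ij}-\eta_{ji}$ defines an $L^2$-harmonic form. This form is closed because $X_\Lambda$ is complete. Then $Z_lA_{ij}$ is symmetric in $l,i$ and antisymmetric in $i,j$, hence zero. Likewise $\bar Z_lA_{ij}=0$. So $A$ is a constant antisymmetric matrix commuting with $\SO(n)$, and $A=0$. The second assertion now follows from \eqref{eqn:closed}, since $X_l=Z_l+\bar Z_l$.
\end{proof}

\begin{proposition}\label{prop:Phi}
We have $\Phi\geq0$ and $\int_1^\infty\Phi(x)\,dx=(k-s(D))\deg D$.
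\end{proposition}

\begin{proof}
The $X_i$ generate $\SO^+(1,n)$, whose symmetric space is the real hyperbolic space $\HH^n$ of curvature $-1$. For a trace-free real symmetric matrix $B$ we put
\[
\beta_{ij}(h)=\int_{\Lambda\backslash G}\eta_{ij}(gh)\tr(B\eta(g))\,dg,\qquad h\in\SO^+(1,n).
\]
By Lemma \ref{lem:codazzi}, $\beta$ is a trace-free symmetric tensor on $\HH^n$ whose covariant derivative is totally symmetric. So it is divergence-free, and commuting covariant derivatives gives $\sum_l\nabla_l\nabla_l\beta=-n\beta$.

Let $x$ be the hyperbolic cosine of the distance from the origin. It satisfies $\nabla_i\nabla_jx=x\delta_{ij}$. Consequently the function $W=\beta(\nabla x,\nabla x)$ satisfies
\[
\Delta W=(2-n)W.
\]
The map $B\mapsto W$ is linear and $\SO(n)$-equivariant. So on each sphere around the origin, $W$ is a multiple of the quadratic spherical harmonic $B(\vartheta)$. Take $B$ with $\tr(B\eta)=\eta_{11}$. Evaluating at $h_\tau$, we find that $W$ is a nonzero constant times $(x^2-1)\Phi(x)B(\vartheta)$. The equation for $W$ becomes
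\begin{equation}\label{eqn:ode}
(x^2-1)\Phi''+(n+4)x\Phi'+3n\Phi=0.
\end{equation}
This is the equation of a spherical function on $\HH^{n+4}$. Its solution regular at $x=1$ is
\[
\Phi(\cosh\tau)=\Phi(1)\int_{S^{n+3}}(\cosh\tau+\vartheta_1\sinh\tau)^{-3}d\vartheta\ \geq0,
\]
where $d\vartheta$ is the uniform probability measure. The exponents of \eqref{eqn:ode} at infinity are $-3$ and $-n$. So we may integrate \eqref{eqn:ode} by parts over $[1,\infty)$, and we obtain
\[
\int_1^\infty\Phi\,dx=\frac{n+2}{2(n-1)}\,\Phi(1).
\]

The $\SO(n)$-average of $\eta_{11}^2$ is $2\tr(\eta^2)/(n(n+2))$. Therefore
\[
\int_1^\infty\Phi\,dx=\frac{1}{n(n-1)}\int_{X_\Lambda}\tr(\eta^2)\,\omega^n=-\int_{X_\Lambda}\eta^2\wedge\omega^{n-2},
\]
and we conclude by \eqref{eqn:norm}.
\end{proof}

\subsection{The potential part}\label{ssec:Psi}

We need a decay estimate with no logarithmic loss and with a constant independent of $n$. For $n\geq5$ we obtain it by restriction to a unipotent radical, a method going back to Kazhdan and Howe (cf.~\cite{Li}).

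\begin{proposition}\label{prop:Psi}
Let $\pi$ be a unitary representation of $G$ with no nonzero invariant vector, and let $v$ be a $K$-fixed unit vector. Then $|\la\pi(h_\tau)v,v\ra|\leq2/\cosh\tau$. In particular,
\[
|\Psi(x)|\leq2\Psi(1)/x.
\]
\end{proposition}

\begin{proof}
Let $n\geq5$, and write $h=h_\tau$ and $x=\cosh\tau$. The unipotent radical of the stabilizer of $\R(f_2+e_n)$ is the vector group $U=\la f_1,e_1,\dots,e_{n-1}\ra$. It is normalized by $h$ and by $\SO(n-1)\subset K$, which act on it in the standard way. Identify $U$ with its dual, and let $\mathcal{E}$ be the projection-valued measure of $\pi|_U$. By the Howe-Moore theorem \cite{HM}, no nonzero vector is fixed by a noncompact closed subgroup, so $\mathcal{E}$ vanishes on every proper linear subspace. The probability measure $\varpi=\la\mathcal{E}v,v\ra$ is $\SO(n-1)$-invariant.

For $y=y_0f_1+y'\in U$ put $J(y)=|y'|^{3-n}$ and $\phi(y)=(J(y)/J(h^{-1}y))^{1/2}$. By the Cauchy-Schwarz inequality,
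\[
|\la\pi(h)v,v\ra|^2\leq\|\phi(\mathcal{E})\pi(h)v\|^2\,\|\phi(\mathcal{E})^{-1}v\|^2=\int\frac{J(hy)}{J(y)}d\varpi\cdot\int\frac{J(h^{-1}y)}{J(y)}d\varpi.
\]
The $\SO(n-1)$-average of either integrand has the form
\[
\int_{S^{n-2}}|A\vartheta+c\,e_1|^{3-n}d\vartheta,\qquad A={\rm diag}(x,1,\dots,1),\quad c\in\R.
\]
This is the Newtonian potential in $\R^{n-1}$ of the equilibrium measure of the ellipsoid $A(S^{n-2})$. By Newton's theorem it is constant inside the ellipsoid and smaller outside. The interior value is given by the classical formula
\[
\frac{n-3}{2}\int_0^\infty(x^2+t)^{-1/2}(1+t)^{-(n-2)/2}dt\leq\frac{n-3}{n-4}\cdot\frac1x\leq\frac2x.
\]

When $n=4$, we have $G={\rm SU}(2,2)/\pm1$, and we may assume that $\pi$ is irreducible. Then $\la\pi(g)v,v\ra$ is a spherical function $\phi_\nu(g)$. We use the coordinates of \S\ref{sec:convention}, in which $\rho=(2,1)$. By the classification of Knapp-Speh \cite{KS}, the parameter of a nontrivial spherical unitary representation satisfies $|{\rm Re}\,\nu_1|+|{\rm Re}\,\nu_2|\leq1$. So ${\rm Re}\,\nu$ is in the convex hull of the Weyl orbit of $(1,0)$, and $|\phi_\nu|\leq\phi_{(1,0)}$. Since $(1,0)=\rho-(1,1)$, the value $\phi_{(1,0)}(g)$ is the average of $|g(l_1\wedge l_2)|^{-1}$ over the isotropic planes, where $|l_1\wedge l_2|=1$ in a $K$-invariant Euclidean norm. Hence
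\[
\phi_{(1,0)}(h_\tau)=\int_{S^3}(\cosh\tau+\vartheta_1\sinh\tau)^{-1}d\vartheta=\frac{2}{1+\cosh\tau}.\qedhere
\]
\end{proof}

\subsection{Counting pairs on a disc}\label{ssec:count}

Let $\HH\subset\D$ be the orbit of $o$ under $\SO^+(\la f_1,f_2,e_1\ra)$. It is a holomorphic disc on which $\LL$ restricts to the canonical bundle. We give it the metric of curvature $-1$, so that $h_\tau o$ has distance $|\tau|$ from $o$, and $dm=\omega|_{\HH}$ is the area form divided by $2\pi$. Functions of $x=\cosh({\rm distance})$ are regarded both as radial functions on $\HH$ and as functions on $\HH\times\HH$. On radial functions,
\[
dm=dx,\qquad\Delta=\frac{d}{dx}(x^2-1)\frac{d}{dx}.
\]

\begin{proposition}\label{prop:count}
For every smooth compactly supported radial function $\psi\geq0$,
\begin{equation}\label{eqn:count}
\psi(1)\deg D\leq\int_1^\infty\psi\cdot(k\deg D+\Phi)\,dx+\int_1^\infty(\Delta^2\psi)\,\Psi\,dx.
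\end{equation}
\end{proposition}

\begin{proof}
Each $g\in\Lambda\backslash G$ defines a map $\iota_g\colon\HH\to X_\Lambda$, $z\mapsto gz$. For almost every $g$ its image is not contained in $Z$. Then $\Xi_g=\iota_g^*[Z]$ is a locally finite sum of point masses with positive integer multiplicities. By \eqref{eqn:hodge}, for a test function $\zeta$ on $\HH$,
\begin{equation}\label{eqn:three}
\Xi_g(\zeta)=k\int\zeta\,dm+\int\zeta\,\iota_g^*\eta+\frac12\int(\Delta\zeta)\,(u\circ\iota_g)\,dm.
\end{equation}
The density of $\iota_g^*\eta$ at the point $ho\in\HH$ is $\eta_{11}(gh)$.

The three terms of \eqref{eqn:three} are mutually orthogonal in $L^2(\Lambda\backslash G)$. For the first term this holds because either $k=0$, or $\eta_{11}$ and $u$ have mean zero. For the other two, consider the projection of a right translate of $\eta_{11}$ to the $K$-fixed vectors. It is a harmonic $L^2$-function on $X_\Lambda$, hence constant, hence orthogonal to $u$.

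It follows that the measure $\mathcal{M}=\int\Xi_g\otimes\Xi_g\,dg$ on $\HH\times\HH$ is locally finite, and that as a distribution
\[
\mathcal{M}=k\deg D+\Phi+\Delta_z\Delta_{z'}\Psi=k\deg D+\Phi+\Delta_{z'}^2\Psi.
\]
Here we used that $\Delta_z$ and $\Delta_{z'}$ agree on functions of the distance.

On the other hand, $\Xi_g\otimes\Xi_g$ dominates the image of $\Xi_g$ under the diagonal map, because the multiplicities are integers. The $K$-average of the $(1,1)$-entry of a Hermitian matrix is $1/n$ times its trace, so Fubini's theorem gives the Crofton formula
\[
\int\Xi_g\,dg=\Bigl(\int_Z\omega^{n-1}\Bigr)dm=(\deg D)\,dm.
\]
We obtain \eqref{eqn:count} by evaluating $\mathcal{M}$ on $\zeta(z)\psi(z,z')$, where $\zeta\geq0$ and $\int\zeta\,dm=1$.
\end{proof}

\subsection{Proof of Theorem \ref{upper}}

We have no control over the size of $\Psi(1)$. So we look for a function $\psi$, close to $1$ on a long interval, for which the last term of \eqref{eqn:count} is nonpositive. Put
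\[
E_0(x)=\frac12\log\frac{x+1}{x-1},\qquad E(x)=\int_1^x\frac{1}{y^2-1}\Bigl(\int_1^yE_0\Bigr)dy.
\]
As distributions on $\HH$, we have $\Delta E=E_0$ and $\Delta E_0=-\delta_o$. The function $E$ is continuous and increases from $0$ to a finite limit $E_\infty$. In the variable $t=\log x$, the difference $E_\infty-E$ and each of its derivatives are $O(te^{-t})$ for $t\geq1$.

Fix a smooth function $0\leq\chi\leq1$ which is $1$ on $[0,1]$ and $0$ on $[2,\infty)$. For $S\geq1$ and $0\leq\varepsilon\leq1$ we put
\[
\psi(x)=(1+\varepsilon E(x))\,\chi(t/S).
\]
Then $\psi(1)=1$ and $\Delta^2\psi=-\varepsilon\delta_o+\psi_1$, where $\psi_1$ is smooth and supported in $S\leq t\leq2S$. We have
\[
\Delta=\partial_t^2+\partial_t-e^{-2t}(\partial_t^2-\partial_t),
\]
and every term of $(\partial_t^2+\partial_t)^2$ has order at least $2$. Hence $|\psi_1|\leq C_1/S^2$, where $C_1$ depends only on $\chi$.

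The function $\psi$ is not smooth at $o$. We apply \eqref{eqn:count} to its convolutions with a radial approximate identity and pass to the limit, which is possible since $\Psi$ is continuous. By Proposition \ref{prop:Psi}, the last term becomes
\[
-\varepsilon\Psi(1)+\int\psi_1\Psi\,dx\leq\Psi(1)\Bigl(-\varepsilon+\frac{2C_1}{S^2}\int_{e^S}^{e^{2S}}\frac{dx}{x}\Bigr)=\Psi(1)\Bigl(-\varepsilon+\frac{2C_1}{S}\Bigr).
\]
Assume $S\geq2C_1$ and take $\varepsilon=2C_1/S$, so that this bound is zero. Since $\psi\leq1+\varepsilon E_\infty$, Proposition \ref{prop:Phi} gives
\[
\deg D\leq(1+\varepsilon E_\infty)\bigl(k(e^{2S}-1)+k-s(D)\bigr)\deg D.
\]
Therefore $s(D)\leq-1+\varepsilon E_\infty+ke^{2S}$. This is Theorem \ref{upper} with $C_0=\max(1,2C_1,2C_1E_\infty)$, which is independent of $n$, $\Gamma$ and $D$. The proof of Theorem \ref{main} is complete.

\end{document}
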